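\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp stability for the $k$-plane transform]{Sharp stability for the $k$-plane transform\\ with optimal dependence on the dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish stability of the sharp endpoint inequality for the $k$-plane transform on $\R^d$, for all $1\le k\le d-1$ and without symmetry assumptions. The stability exponent is optimal, and so is the dependence of the constant on $d$ and $k$. As a consequence we obtain the Busemann--Straus--Grinberg inequality for arbitrary measurable sets with a quadratic remainder, again with a constant of optimal order.
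\end{abstract}

\maketitle

\section{Introduction and main results}

This paper has two aims. The first is to prove stability of the sharp $k$-plane transform inequality. Drouot \cite{Dr15} did so for hyperplanes and, in higher codimension, for radial functions. The general case, which contains the X-ray transform in dimensions $d\geq3$, has to our knowledge remained open. The second aim is to find out how the stability constant depends on the two dimensions involved. This is new for hyperplanes as well, where it gives a dimension-free remainder in Busemann's intersection inequality. Our starting point is the work of Frank, Peteranderl, and Read \cite{FPR}, who carried the method of Figalli and Zhang \cite{FZ} over from the gradient to a nonlocal positive operator, the harmonic extension.

\subsection{The $k$-plane inequality and its stability}
Let $1\le k\le d-1$. Throughout the paper,
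\[
n\coloneqq d+1,\qquad m\coloneqq k+1,\qquad p\coloneqq\frac nm,\qquad \kappa\coloneqq\frac{m(n-m)}{n}.
\]
Thus $2\le m\le n-1$, and $\kappa$ is within a factor $2$ of $\min\{k+1,d-k\}$. A constant is called \emph{absolute} if it depends on neither dimension.

\subsubsection*{The transform on Euclidean space}
For $f:\R^d\to\R$ and an affine $k$-plane $\pi$, let $\mathcal Tf(\pi)\coloneqq\int_\pi f$. With a motion-invariant measure on the set of $k$-planes, one has
\begin{equation}\label{eq:kplane}
\|\mathcal Tf\|_{d+1}\le C_{d,k}\|f\|_{L^p(\R^d)}.
\end{equation}
Here $C_{d,k}$ denotes the best constant. Equality holds exactly for the functions
\[
h(x)=a\,(1+|Lx|^2)^{-\frac{k+1}2},
\]
where $a\in\R$ and $L$ is an invertible affine map \cite{Ch14,Dr14,Fl}. We write $f^{\langle s\rangle}\coloneqq|f|^s\operatorname{sgn}f$.

\begin{theorem}\label{thm:euclid}
There is an absolute constant $c>0$ such that, whenever $1\le k\le d-1$ and $\|f\|_{L^p(\R^d)}=1$,
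\[
1-\Big(\frac{\|\mathcal Tf\|_{d+1}}{C_{d,k}}\Big)^{d+1}\ge c\,\min\Big\{1,\ \kappa\,\inf_h\int_{\R^d}\big(f^{\langle p/2\rangle}-h^{\langle p/2\rangle}\big)^2\dd x\Big\}.
\]
The infimum runs over the optimizers $h$ with $\|h\|_{L^p(\R^d)}=1$.
\end{theorem}

\subsubsection*{Sections of sets}
Let $G$ be the Grassmannian of $m$-dimensional linear subspaces of $\R^n$, with its rotation-invariant probability measure $\mu$, and let $B^n$ be the unit ball. The inequality of Busemann, Straus, and Grinberg \cite{Bu,BS,Gr} says that
\[
\int_G\Big(\frac{|K\cap E|}{|B^m|}\Big)^n\dd\mu(E)\le1\qquad\text{if }K\subset\R^n\text{ and }|K|=|B^n|.
\]
For $m=n-1$ this is Busemann's intersection inequality. Let $\alpha(K)$ be the infimum of $|K\triangle\mathcal E|/|K|$ over the centered ellipsoids $\mathcal E$ with $|\mathcal E|=|K|$.

\begin{theorem}\label{thm:sets}
There is an absolute constant $c>0$ such that, whenever $2\le m\le n-1$ and $K\subset\R^n$ is measurable with $|K|=|B^n|$,
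\[
1-\int_G\Big(\frac{|K\cap E|}{|B^m|}\Big)^n\dd\mu(E)\ge c\,\min\big\{1,\ \kappa\,\alpha(K)^2\big\}.
\]
\end{theorem}

\subsubsection*{Discussion of the main results}
\begin{enumerate}
\item[(a)] In both theorems the power $2$ of the distance cannot be lowered, and $\kappa$ cannot be replaced by a quantity of larger order; see Section \ref{sec:opt}. The minimum with $1$ is needed because the left sides never exceed $1$.

\item[(b)] The integral in Theorem \ref{thm:euclid} controls the usual distances. If $p\le2$, it is at least an absolute constant times $\|f-h\|_p^2$, by H\"older's inequality. If $p>2$, its integrand is at least $c_p(|f-h|^p+|h|^{p-2}(f-h)^2)$. So the stability exponent in $L^p$ is $\max\{2,p\}$, as in \cite{FZ}, and for $p>2$ we get a two-term remainder as in \cite{FPR}. The change occurs at $2k=d-1$.

\item[(c)] Theorem \ref{thm:euclid} implies that normalized optimizing sequences for \eqref{eq:kplane} are relatively compact up to affine maps. For $k=d-1$ this is a theorem of Christ \cite{Ch14}. Our proof uses no such compactness, and $c$ could in principle be computed.

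\item[(d)] The set in Theorem \ref{thm:sets} need not be convex, star-shaped, symmetric, or bounded.

\item[(e)] When $\kappa$ times the squared distance is large, one may ask whether the left sides are exponentially close to $1$. We do not address this question.
\end{enumerate}

\subsection{Passing to the sphere}
Let $\sigma$ be the uniform probability measure on $\Sph^{n-1}$. All functions on $\Sph^{n-1}$ will be real and \emph{even}. For $E\in G$, let $Ru(E)$ be the mean of $u$ over $\Sph^{n-1}\cap E$. Central projection turns \eqref{eq:kplane} into
\begin{equation}\label{eq:sph}
\|Ru\|_{L^n(G)}\le\|u\|_{L^p(\Sph^{n-1})}.
\end{equation}
Both sides are unchanged if $u$ is replaced by
\[
u_A(\omega)\coloneqq|A\omega|^{-m}u(A\omega/|A\omega|),\qquad A\in SL(n);
\]
see Appendix \ref{app}. The normalized optimizers are $\pm h_A$, where $h_A(\omega)\coloneqq|A\omega|^{-m}$. For $\|u\|_p=1$ we put
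\[
\delta(u)\coloneqq1-\|Ru\|_n^n,\qquad \dist(u)\coloneqq\inf_{A,\pm}\big\|u^{\langle p/2\rangle}\pm h_A^{p/2}\big\|_2 .
\]
If in addition $u\ge0$, we define for $r>1$
\begin{equation}\label{eq:Dr}
D_r(u)\coloneqq1-\sup_A\int u_A^{p/r}\dd\sigma=1-\sup_A\int u^{p/r}h_A^{p-p/r}\dd\sigma .
\end{equation}
Then $\dist(u)^2=2D_2(u)$. The first part of the next theorem is equivalent to Theorem \ref{thm:euclid}. The second part determines the deficit up to an absolute factor.

\begin{theorem}\label{thm:sph}
There is an absolute constant $c>0$ such that $\|u\|_p=1$ implies
\begin{equation}\label{eq:main}
\delta(u)\ge c\min\{1,\kappa\dist(u)^2\}.
\end{equation}
If moreover $p\le2$ and $u\ge0$, then
\begin{equation}\label{eq:two}
c\min\{1,nD_p(u)\}\le\delta(u)\le\min\{1,nD_p(u)\}.
\end{equation}
\end{theorem}

\subsection{Some background}
Inequality \eqref{eq:kplane} was proved for all $k$ by Christ \cite{Ch84}. Baernstein and Loss \cite{BL} conjectured its sharp form and settled some cases. Christ \cite{Ch14} found the optimizers for $k=d-1$. For general $k$, Drouot \cite{Dr14} found the best constant and Flock \cite{Fl} all optimizers. On the geometric side, Gardner \cite{Ga} treated the inequality for sections of bounded Borel sets, including the cases of equality. A monotone flow for the Radon transform is studied in \cite{Gal}.

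The closest earlier work is \cite{Dr15}. It gives quantitative forms of \eqref{eq:kplane} for $k=d-1$, and for radial $f$ if $k<d-1$. It relies on compactness of optimizing sequences, which was available in those cases and which gives no control of the constants.

\subsubsection*{Stability of functional inequalities}
The scheme of a global-to-local reduction followed by a local bound goes back to Bianchi and Egnell \cite{BE}. Figalli and Zhang \cite{FZ} showed how to obtain the local bound without a Hilbert space structure. Their method was extended to integral operators in \cite{FPR}, and further in \cite{YZ}. Constants of optimal order in the dimension were obtained for the Sobolev inequality by Dolbeault, Esteban, Figalli, Frank, and Loss \cite{DEFFL}; see \cite{ZZ} for the $p$-Sobolev inequality.

\subsection{Overview and notation}
From \cite{FPR} we take the plan of the local analysis. One obtains orthogonality conditions by maximizing an integral over the symmetry group. One applies the linear spectral gap only where the perturbation is pointwise small. The rest is controlled through a bound of Orlicz type, which comes from applying the sharp inequality to auxiliary functions.

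Two further estimates make this plan uniform in $n$ and $m$. For $p$ near $1$, inequality \eqref{eq:sph} controls only the upper tail of $Ru$. We bound the lower tail by adapting an argument of Klartag and Regev \cite{KR}. For large $p$, it gives no gain on those subspaces in which the large values of $u$ carry a fraction close to $1/m$ of the integral. Proposition \ref{prop:tail} shows that such subspaces are too rare to matter. The global step consists in stopping a symmetrization flow at a prescribed distance from the optimizers, an idea from \cite{Ch17,DEFFL}.

Section \ref{sec:2} reduces the theorems to a non-linear spectral gap inequality. That inequality is proved in Section \ref{sec:3} for $p\le3/2$ and in Section \ref{sec:4} for $p>3/2$. Section \ref{sec:opt} concerns optimality.

The letters $c,C$ and the symbol $\lesssim$ refer to absolute constants. We write $\bar w\coloneqq\int w\dd\sigma=\int Rw\dd\mu$, and $\cH_\ell$ is the space of spherical harmonics of degree $\ell$. Subsets of the sphere are measurable and symmetric under $\omega\mapsto-\omega$.

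\section{Stability for the $k$-plane inequality}\label{sec:2}

\subsection{Strategy of the proof}
From now on,
\[
r\coloneqq p\quad\text{if }p\le\tfrac32,\qquad r\coloneqq2\quad\text{if }p>\tfrac32 .
\]
Let $\mathcal P$ be the set of $u\ge0$ with $\|u\|_p=1$. The proof rests on two propositions.

\begin{proposition}[Global-to-local reduction]\label{prop:global}
Let $u\in\mathcal P$, $0<t<D_r(u)$, and $\eta>0$. Then there is a $\tilde u\in\mathcal P$ with $D_r(\tilde u)=t$ and $\delta(\tilde u)\le\delta(u)+\eta$.
\end{proposition}

\begin{proposition}[Local bound]\label{prop:local}
There is an absolute constant $\delta_0>0$ such that every $u\in\mathcal P$ with $mD_r(u)\le\delta_0$ satisfies $\delta(u)\ge mD_r(u)/16$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:sph} and \ref{thm:euclid}]
Let $u\in\mathcal P$. If $mD_r(u)>\delta_0$, use Proposition \ref{prop:global} with $t=\delta_0/m$, apply Proposition \ref{prop:local} to $\tilde u$, and let $\eta\to0$. In either case,
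\begin{equation}\label{eq:Dbound}
\delta(u)\ge\tfrac1{16}\min\{\delta_0,mD_r(u)\}.
\end{equation}
For $a,b>0$, the function $\theta\mapsto\theta a+(1-\theta)b-a^\theta b^{1-\theta}$ is concave and vanishes at $0$ and $1$. Comparing its values at $1/p$ and $1/2$, we find
\[
(1-1/p)\dist(u)^2\le D_p(u)\le\dist(u)^2\qquad\text{if }p\le2 .
\]
Since $\kappa=m(1-1/p)$, this and \eqref{eq:Dbound} give \eqref{eq:main} on $\mathcal P$, as well as the lower bound in \eqref{eq:two}. The upper bound follows from $\|Ru\|_n=\|Ru_A\|_n\ge\int u_A\dd\sigma$.

If $u$ changes sign, we may assume that $a\coloneqq\|u_-\|_p^p\le1/2$. From $|Ru|^n\le(Ru_+)^n+(Ru_-)^n$ and \eqref{eq:sph} we get
\[
\delta(u)\ge1-(1-a)^m-a^m\ge1-(1-a)^{m-1}\ge\tfrac13\min\{1,ma\}.
\]
Also $\delta(u)\ge\delta(|u|)$ and $\dist(u)\le\dist(|u|)+2\sqrt a$. As $\kappa\le m$, this proves \eqref{eq:main}. Theorem \ref{thm:euclid} follows by the change of variables in Appendix \ref{app}.
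\end{proof}

For a set $K\subset\R^n$ of finite measure, let
\[
u_K(\omega)\coloneqq\frac m2\int_\R\1_K(s\omega)|s|^{m-1}\dd s,\qquad V_K(\omega)\coloneqq\frac n2\int_\R\1_K(s\omega)|s|^{n-1}\dd s .
\]
By the bathtub principle $u_K^p\le V_K$, with equality if $K$ is symmetric and star-shaped. Polar coordinates and $|u_K-u_{K'}|\le u_{K\triangle K'}$ then give
\begin{equation}\label{eq:uK}
Ru_K(E)=\frac{|K\cap E|}{|B^m|},\qquad\|u_K\|_p^p\le\frac{|K|}{|B^n|},\qquad\|u_K-u_{K'}\|_p^p\le\frac{|K\triangle K'|}{|B^n|}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sets}]
Let $V\coloneqq V_K$, so that $\bar V=1$, and let $\theta\coloneqq1/p$. The set $I_\omega\coloneqq\{s^{\langle n\rangle}:s\omega\in K\}$ has length $2V(\omega)$. Define $a(\omega)\in[0,V(\omega)]$ by $2a=|I_\omega\setminus[-V,V]|$. Where $0<V<\infty$, the bathtub principle and the binomial series give
\[
u_K=\frac\theta2\int_{I_\omega}|t|^{\theta-1}\dd t\le(V-a)^\theta+(V+a)^\theta-V^\theta\le V^\theta\Big(1-\theta(1-\theta)\frac{a^2}{V^2}\Big).
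\]
Hence $u_K^p\le V-\frac12(1-\theta)a^2/V$. By \eqref{eq:sph} and the Cauchy--Schwarz inequality,
\[
1-\|Ru_K\|_n^n\ge1-\|u_K\|_p^n\ge1-e^{-\kappa\bar a^2/2}.
\]
The star-shaped set $K'$ with radial function $V^{1/n}$ satisfies $|K\triangle K'|=2\bar a|K|$. Moreover $u_K\le u_{K'}\in\mathcal P$, so $1-\|Ru_K\|_n^n\ge\delta(u_{K'})$. Finally,
\[
\alpha(K')=\inf_A\|V-h_A^p\|_1\le2\dist(u_{K'}).
\]
Since $\alpha(K)\le2\bar a+\alpha(K')$, the claim follows from \eqref{eq:main}.
\end{proof}

\subsection{Global-to-local reduction via symmetrization}
We use the flow of Rogers \cite{Ro} and of Brascamp, Lieb, and Luttinger \cite{BLL}. Their rearrangement inequality was applied to the $k$-plane transform in \cite{Ch84}, and continuous Steiner symmetrization was applied to intersection bodies in \cite{MSY}.

\begin{proof}[Proof of Proposition \ref{prop:global}]
\emph{Step 1.} Let $K$ be a finite union of convex polytopes. Each line parallel to $e_n$ meets $K$ in finitely many intervals. Translate each interval with velocity equal to minus the last coordinate of its midpoint, and merge intervals when they meet. This defines sets $K_s$, $0\le s\le\infty$, of equal volume, which depend continuously on $s$ in measure. The set $K_\infty$ is the Steiner symmetral of $K$. Up to a null set it is again a finite union of polytopes.

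We claim that $\|Ru_{K_s}\|_n$ is nondecreasing. Almost every $E\in G$ is the graph of a linear map $M:\R^m\to\R^{n-m}$. In these coordinates $\mathrm d\mu$ is a multiple of $\det(1+M^TM)^{-n/2}\dd M$, and the area element of $E$ is $\det(1+M^TM)^{1/2}\dd x$. So $\|Ru_K\|_n^n$ is a constant multiple of
\[
\iint\prod_{i=1}^n\1_K(x_i,Mx_i)\dd M\dd x_1\cdots\mathrm dx_n .
\]
Fix $x_1,\dots,x_n$ spanning $\R^m$, and fix all rows of $M$ except the last one, $b\in\R^m$. The integral over $b$ is a finite sum of volumes
\[
\big|\{b:\ |b\cdot x_i-c_i|\le l_i\ \text{for }i=1,\dots,n\}\big|.
\]
Between two merging times, the flow multiplies all $c_i$ by a common decreasing factor $\lambda>0$. By the Brunn--Minkowski inequality each volume is an even, log-concave function of $\lambda$. This proves the claim.

\emph{Step 2.} We have $u=u_K$ for the star-shaped set $K$ with radial function $u^{1/m}$, and $|K|=|B^n|$. The functional $D_r$ is continuous on $\mathcal P$, because
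\[
|D_r(u)-D_r(u')|\le\|u^{p/r}-(u')^{p/r}\|_r .
\]
By \eqref{eq:uK} we can therefore find a finite union of polytopes $K'$ with $|K'|=|B^n|$,
\[
\|Ru_{K'}\|_n^n\ge1-\delta(u)-\eta,\qquad D_r\big(u_{K'}/\|u_{K'}\|_p\big)>t.
\]
Suitable successive Steiner symmetrals of $K'$ converge in measure to $B^n$ \cite{BLL}. Join them by the flows of Step 1 to a path $K'_s$. Then $\tilde u_s\coloneqq u_{K'_s}/\|u_{K'_s}\|_p$ is a continuous path in $\mathcal P$ that comes arbitrarily close to the constant $1$. So $D_r(\tilde u_s)=t$ for some $s$. Since $\|u_{K'_s}\|_p\le1$, Step 1 gives $\delta(\tilde u_s)\le\delta(u)+\eta$.
\end{proof}

\subsection{Spectral gaps}
The following proposition is the core of the paper.

\begin{proposition}[Non-linear spectral gap inequality]\label{prop:gap}
There is an absolute constant $\beta_0\in(0,1)$ with the following property. Let $0\le u\in L^p(\Sph^{n-1})$, and suppose that $u^{p/r}-1$ is orthogonal to $\cH_0\oplus\cH_2$ and that $\beta\coloneqq m(\|u\|_p^p-1)\le\beta_0$. Then
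\[
\|Ru\|_n^n\le1+\tfrac78\beta .
\]
\end{proposition}

By Jensen's inequality $\beta>0$ unless $u=1$, a case we ignore from now on. We first record the linear theory. The singular values of $R$ are classical, and we recall their computation. We write $(a)_\ell\coloneqq a(a+1)\cdots(a+\ell-1)$.

\begin{lemma}[Spectrum of $R^*R$]\label{lem:spec}
The operator $R^*R$ acts on $\cH_{2\ell}$ as multiplication by
\[
\Lambda_\ell=\frac{(\frac12)_\ell\,(\frac{n-m}2)_\ell}{(\frac m2)_\ell\,(\frac{n-1}2)_\ell}.
\]
This sequence is decreasing, and
\begin{equation}\label{eq:Lambda}
\binom n2\Lambda_1=\frac{mp(p-1)}2,\qquad\Lambda_2\le\frac34\Lambda_1,\qquad\sqrt{\Lambda_\ell}\le\big(2\ell\sqrt{\Lambda_1}\big)^\ell .
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho$ be a coordinate of a uniform random point of $\Sph^{m-1}$. By the Funk--Hecke formula, $\Lambda_\ell$ is the expectation of the normalized Gegenbauer polynomial
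\[
{}_2F_1\big(-\ell,\ell+\tfrac{n-2}2;\tfrac{n-1}2;1-\rho^2\big).
\]
As $\E(1-\rho^2)^i=(\frac{m-1}2)_i/(\frac m2)_i$, this expectation equals ${}_3F_2(-\ell,\ell+\frac{n-2}2,\frac{m-1}2;\frac{n-1}2,\frac m2;1)$. The Pfaff--Saalsch\"utz formula gives the stated value. The other claims follow from
\[
\frac{\Lambda_{\ell+1}}{\Lambda_\ell}=\frac{1+2\ell}{m+2\ell}\cdot\frac{n-m+2\ell}{n-1+2\ell}\le(2\ell+1)^2\Lambda_1 .\qedhere
\]
\end{proof}

Let $\Pi w$ be $w$ with its components in $\cH_0\oplus\cH_2$ removed. For $w\in L^p$ we have $Rw\in L^2(G)$, and $R\Pi w$ is the projection of $Rw$ onto the orthogonal complement of $R(\cH_0\oplus\cH_2)$. Together with the lemma, this gives
\begin{equation}\label{eq:lingap}
\|R\Pi w\|_2\le\|Rw-\bar w\|_2,\qquad\binom n2\|R\Pi w\|_2^2\le\frac38\,mp(p-1)\|w\|_2^2 .
\end{equation}

\subsection{Orthogonality conditions}
We deduce the local bound from Proposition \ref{prop:gap}. The choice of position follows the treatment of the dual inequality in \cite[Section 3]{FPR}.

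\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $\delta_0\coloneqq\beta_0/6$ and $D\coloneqq D_r(u)\le\delta_0/m$. Suppose that $A\to\infty$ in $SL(n)$. Along a subsequence $A/\|A\|$ converges to a nonzero matrix, so $h_A\to0$ almost everywhere. Hence $h_A^{p-p/r}$, which has norm one in $L^{r/(r-1)}$, tends to zero weakly in that space. It follows that the supremum in \eqref{eq:Dr} is attained.

By invariance we may assume that it is attained at the identity. Differentiating along $A=e^{tX}$ gives $\int u^{p/r}\,\omega\cdot X\omega\dd\sigma=0$ for every trace-free symmetric matrix $X$. So $(1-D)^{-r/p}u$ satisfies the orthogonality conditions of Proposition \ref{prop:gap}, with
\[
\beta=m\big((1-D)^{-r}-1\big)\in[mD,6mD].
\]
Therefore
\[
\delta(u)\ge1-\frac{1+7\beta/8}{(1+\beta/m)^m}\ge\frac{\beta}{8(1+\beta)}\ge\frac{mD}{16}.\qedhere
\]
\end{proof}

\section{The non-linear spectral gap for $p\le3/2$}\label{sec:3}

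In this section $p\le3/2$, and $j\coloneqq n-m=m(p-1)\geq 1$ denotes the codimension.

\subsection{Preliminaries on the expansion}
For $t\ge-1$ let
\[
\phi(t)\coloneqq\frac{(1+t)^p-1-pt}{p(p-1)}=\int_0^t(t-s)(1+s)^{p-2}\dd s .
\]

\begin{lemma}[Elementary inequalities]\label{lem:phi}
Let $N\ge1$.
\begin{enumerate}
\item[(a)] $\phi(|t|)\le\phi(t)$ for $t\geq-1$, and $t^2\le\frac{11}5\phi(t)$ for $|t|\le\frac1{10}$.
\item[(b)] $\phi(t)\ge(1+t)\log(1+t)-t$ and $\phi(Nt)\le N^2\phi(t)$ for $t\ge0$.
\item[(c)] $\phi(Nt)\lesssim N^{3/2}\phi(t)$ for $t\ge\frac1{10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) hold because $\phi''$ is decreasing and $\phi''(s)\ge1/(1+s)$ for $s\ge0$. For (c), note that $2-p\ge1/2$ implies
\[
(1+Ns)^{p-2}\le N^{-1/2}(1+s^{-1/2})(1+s)^{p-2}\qquad\text{for }s>0.
\]
Insert this in $\phi(Nt)=N^2\int_0^t(t-s)(1+Ns)^{p-2}\dd s$ and split the integral at $s=1$. The result is $\phi(Nt)\le2N^{3/2}(\phi(t)+t)$. By (a) and convexity, $t\lesssim\phi(t)$ for $t\ge\frac1{10}$.
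\end{proof}

\subsection{A bound of Orlicz type}
We first show that $R\1_S$ is rarely much smaller than its mean. For hyperplanes, the estimate and its method of proof are due to Klartag and Regev \cite{KR}.

\begin{lemma}[Lower tail]\label{lem:KR}
Let $S\subset\Sph^{n-1}$ and $\cB\subset G$ have positive measure. Then
\[
\frac1{\mu(\cB)}\int_\cB\big(\sigma(S)-R\1_S\big)\dd\mu\lesssim\sqrt{\Lambda_1}\,\sigma(S)\log\frac e{\sigma(S)}\,\log\frac e{\mu(\cB)} .
\]
\end{lemma}

\begin{proof}
Call the two logarithms $a$ and $b$, and let $x\coloneqq\sqrt{\Lambda_1}\,ab$. The left side is at most $\sigma(S)$, so we may assume that $x\le e^{-14}/4$. Since $\Lambda_1\ge n^{-2}$, we then have $1\le a,b\le n$.

Give $\Sph^{n-1}$ and $G$ the metrics induced by the form $\frac12\operatorname{tr}X^TX$ on $\mathfrak{so}(n)$. Both are symmetric spaces with Ricci curvature $n-2$, and on both the Laplacian is the Casimir operator. As $R$ commutes with rotations, $\cH_{2\ell}$ and $R\cH_{2\ell}$ consist of eigenfunctions of $-\Delta$ with eigenvalue $2\ell(2\ell+n-2)$.

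By the theorem of Bakry and \'Emery \cite{BaE}, on either space $e^{t\Delta}$ is a contraction from $L^2$ to $L^s$ when $1\le s-1\le e^{2(n-2)t}$. So every eigenfunction $H$ with the above eigenvalue satisfies
\[
\|H\|_s\le(s-1)^{\ell+2\ell^2/(n-2)}\|H\|_2 .
\]
For $\ell\geq1$ take $s-1=\max\{1,b/\ell\}$. Then $\mu(\cB)^{-1/s}\le e^\ell$ and $(s-1)^\ell\le e^b\le e^n$. By H\"older's inequality, the norm $b_\ell$ of the projection of $\1_\cB/\mu(\cB)$ onto the eigenspace obeys
\[
b_\ell\le\big(e^7\max\{1,b/\ell\}\big)^\ell .
\]
The corresponding norms $a_\ell$ for $\1_S/\sigma(S)$ obey the same bound with $a$ in place of $b$. Now
\[
\Big|\frac{\int_\cB R\1_S\dd\mu}{\sigma(S)\mu(\cB)}-1\Big|\le\sum_{\ell\ge1}\sqrt{\Lambda_\ell}\,a_\ell b_\ell .
\]
For $\ell\le ab$ we have $\ell\max\{1,a/\ell\}\max\{1,b/\ell\}\le ab$. By \eqref{eq:Lambda} the $\ell$-th term is then at most $(2e^{14}x)^\ell$, and these terms add up to $O(x)$. Let $\ell_0\coloneqq\lfloor ab\rfloor+1$, so that $(a+b)/2\le\ell_0\le2ab$. By the Cauchy--Schwarz inequality the remaining terms add up to at most
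\[
\sqrt{\Lambda_{\ell_0}}\,e^{(a+b)/2}\le(4ex)^{\ell_0}\le4ex.\qedhere
\]
\end{proof}

\begin{proposition}[Orlicz bound]\label{prop:orlicz}
There are absolute constants $c_1,C_1>0$ such that $j\int\phi(|z|)\dd\sigma\le1$ implies
\[
\int_G\big(1+c_1|Rz-\bar z|\big)^n\dd\mu\le C_1 .
\]
\end{proposition}

\begin{proof}
By convexity it is enough to treat $z_+$ and $z_-$ separately and then halve $c_1$. So let $z\ge0$. Jensen's inequality and Lemma \ref{lem:phi}(b) give $\bar z\le2$.

For the upper tail, note that
\[
\|1+z\|_p^p\le1+p\bar z+p/m\le(1+\bar z)^p(1+p/m).
\]
By \eqref{eq:sph}, $\int(1+Rz)^n\dd\mu\le e^p(1+\bar z)^n$. Hence
\[
\int\big(1+\tfrac13(Rz-\bar z)_+\big)^n\dd\mu\le1+e^{3/2}.
\]

For the lower tail, let $z^*$ be the decreasing rearrangement of $z$ on $(0,1)$. By Lemma \ref{lem:phi}(b) and Young's inequality, $ty\le\phi(t)+e^y-1-y$ for $t,y\ge0$. We use this with $t=z^*(s)$ and $y=\lambda\log(1/s)$, where $\lambda\coloneqq1/(2\sqrt j)$, and obtain
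\[
\int_0^\infty\sigma(z>t)\log\frac e{\sigma(z>t)}\dd t=\int_0^1z^*(s)\log\frac1s\dd s\le\frac1\lambda\Big(\frac1j+\frac{\lambda^2}{1-\lambda}\Big)\le\frac3{\sqrt j}.
\]
Let $y>0$ and $\cB\coloneqq\{n(\bar z-Rz)>y\}$. If $\mu(\cB)>0$, apply Lemma \ref{lem:KR} to $S=\{z>t\}$ and integrate in $t$. Since $n^2\Lambda_1\le\frac94j$, we get $y\lesssim\log(e/\mu(\cB))$. Thus $\mu(\cB)\le e^{1-cy}$. For small $c_1$ it follows that
\[
\int\big(1+c_1(\bar z-Rz)_+\big)^n\dd\mu\le\int e^{c_1n(\bar z-Rz)_+}\dd\mu\lesssim1 .\qedhere
\]
\end{proof}

\subsection{Local analysis}
\begin{proof}[Proof of Proposition \ref{prop:gap} for $p\le3/2$]
Let $w\coloneqq u-1$. Then $w=\Pi w$ and $\beta=pj\int\phi(w)\dd\sigma$. By Lemma \ref{lem:phi}(a) and (b), Proposition \ref{prop:orlicz} applies to $\beta^{-1/2}w$. For $\beta\le c_1^2$ it gives
\[
\sum_{s=3}^n\binom ns\int|Rw|^s\dd\mu\le C_1c_1^{-3}\beta^{3/2}.
\]
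So, by the binomial theorem,
\begin{equation}\label{eq:binom}
\|Ru\|_n^n\le1+\binom n2\|Rw\|_2^2+C\beta^{3/2}.
\end{equation}

Write $w=w_1+w_2$ with $w_1\coloneqq w\1_{\{|w|\le1/10\}}$. By \eqref{eq:lingap} and Lemma \ref{lem:phi}(a),
\[
\binom n2\|R\Pi w_1\|_2^2\le\frac38\cdot\frac{11}5\,\beta=\frac{33}{40}\beta .
\]
By Lemma \ref{lem:phi}(c), Proposition \ref{prop:orlicz} applies to $c\beta^{-2/3}w_2$ when $\beta$ is small. Keeping only the quadratic term of the binomial expansion, we get
\[
\binom n2\|R\Pi w_2\|_2^2\le\binom n2\|Rw_2-\bar w_2\|_2^2\lesssim\beta^{4/3}.
\]
Since $Rw=R\Pi w_1+R\Pi w_2$, the right side of \eqref{eq:binom} is at most $1+\frac{33}{40}\beta+C\beta^{7/6}$. As $\frac{33}{40}<\frac78$, the proof is complete.
\end{proof}

\section{The non-linear spectral gap for $p>3/2$}\label{sec:4}

In this section $p>3/2$ and $u$ is as in Proposition \ref{prop:gap}. Thus $v\coloneqq u^{p/2}-1\ge-1$ is orthogonal to $\cH_0\oplus\cH_2$, and $\beta=m\|v\|_2^2$. We always assume that $\beta$ is below a small absolute constant.

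\subsection{Preliminaries on the expansion}
We raise the smallest values of $u$ and rescale the perturbation by setting
\[
\psi\coloneqq\max\{p(u-1),-2\},\qquad\tilde u\coloneqq1+\psi/p\ge u,\qquad F\coloneqq\tilde u^p .
\]

\begin{lemma}[Elementary inequalities]\label{lem:psi}\leavevmode
\begin{enumerate}
\item[(a)] Where $|v|\le\frac12$, we have $|\psi|\le4|v|$ and $\psi=2v-(1-\frac2p)v^2+O(|v|^3)$.
\item[(b)] Everywhere, $\psi\le2v+\frac12v^2$ and $|\psi-2v|\lesssim v^2$. Where $v\ge1$, we have $\psi\lesssim v^{4/3}$.
\item[(c)] Where $\psi>1$, we have $v>\frac25$ and $F\lesssim v^2$. Moreover, $m(\bar F-1)\le5\beta$.
\item[(d)] $|1+t/p|^p\le1+t+Ct^2$ for $|t|\le4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quantity $p(u-1)=p((1+v)^{2/p}-1)$ is nonincreasing in $p$. Hence
\[
2\log(1+v)\le p(u-1)\le\tfrac32\big((1+v)^{4/3}-1\big)\le2v+\tfrac12v^2,
\]
where the last step uses $t^{4/3}\le\frac13t^2+\frac23t$. In particular, the truncation at $-2$ acts only where $v<-\frac12$, and there $F\le1\le4v^2$. These facts and Taylor's formula give (a)--(c). Part (d) follows from Taylor's formula for $|t|\le1$ and from $|1+t/p|^p\le e^{|t|}$ otherwise.
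\end{proof}

Let $\Phi(y)\coloneqq|1+y/n|^n-1-y\ge0$ and $Y\coloneqq mR\psi=n(R\tilde u-1)$. Then
\begin{equation}\label{eq:start}
\|Ru\|_n^n\le\|R\tilde u\|_n^n=1+m\bar\psi+\int\Phi(Y)\dd\mu .
\end{equation}
We shall also apply \eqref{eq:sph} to other functions $1+\chi/p$. Since $(1+x/m)^m\le e^x$, it yields the implication
\begin{equation}\label{eq:amp}
m|\bar\chi|\le b,\quad m\int\big(|1+\chi/p|^p-1-\chi\big)\dd\sigma\le b\quad\Longrightarrow\quad\int\Phi(mR\chi)\dd\mu\le e^{2b}-1+b .
\end{equation}

\subsection{Sections of small sets}
For $0\le\tau<1$ let $P_\tau$ be the operator on $\Sph^{n-1}$ with kernel
\[
P_\tau(\omega,\omega')=(1-\tau^2)(1-2\tau\,\omega\cdot\omega'+\tau^2)^{-n/2}.
\]
It multiplies $\cH_\ell$ by $\tau^\ell$. Beckner \cite{Be} proved that it is a contraction from $L^s$ to $L^{t}$ if $1<s\le t<\infty$ and $\tau^2\le(s-1)/(t-1)$. In particular,
\begin{equation}\label{eq:beckner}
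\langle\1_S,P_\tau\1_S\rangle\le\sigma(S)^{2/(1+\tau)},\qquad\|H\|_4\le3^{\ell/2}\|H\|_2\quad\text{for }H\in\cH_\ell .
\end{equation}

\begin{lemma}[Small sets]\label{lem:small}
Let $S\subset\Sph^{n-1}$ and $a\coloneqq m\sigma(S)\le1$.
\begin{enumerate}
\item[(a)] $\|mR\1_S\|_2^2=o(a)$ as $a\to0$, uniformly in $n$, $m$, and $S$.
\item[(b)] For each $t>0$ there are $C_t,\gamma_t>0$, depending only on $t$, such that
\[
\mu(mR\1_S\ge t)\le C_t\,a^{1+\gamma_t}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho$ be as in the proof of Lemma \ref{lem:spec}. Let $\xi$ be an independent Beta variable with parameters $(\frac{n-m}2,\frac{m-1}2)$, and let $\tau\coloneqq|\rho|\sqrt\xi$. Lemma \ref{lem:spec} says that $\Lambda_\ell=\E\tau^{2\ell}$. Hence
\begin{equation}\label{eq:mix}
R^*R=\E P_\tau\qquad\text{on even functions.}
\end{equation}
We need two facts about $\rho$. First, comparison of moments gives $\E e^{\lambda\rho}\le e^{\lambda^2/(2m)}$, and therefore $\E m^{4\tau}\le2e^{8(\log m)^2/m}\lesssim1$. Second, $|\rho|$ is stochastically largest when $m=2$, as one sees by writing a point of $\Sph^{m-1}$ as a normalized Gaussian vector.

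(a) By \eqref{eq:mix}, \eqref{eq:beckner}, and the Cauchy--Schwarz inequality,
\[
\|mR\1_S\|_2^2\le\E\big[a^{2/(1+\tau)}m^{2\tau}\big]\lesssim a\,\big(\E a^{1-|\rho|}\big)^{1/2}\le a\Big(\frac2\pi\int_0^{\pi/2}a^{1-\cos s}\dd s\Big)^{1/2}=o(a).
\]

(b) The two facts also give
\[
\mathbb P(|\rho|>\tau_0)\le\min\big\{2e^{-m\tau_0^2/2},\tfrac2\pi\arccos\tau_0\big\}.
\]
So there is a $\tau_0\in(0,1)$, depending only on $t$, such that $\mathbb P(|\rho|>\tau_0)\le t/(2m)$ for all $m\ge2$.

Choose $E$ according to $\mu$, and then choose $\omega,\omega'$ independently and uniformly in $\Sph^{n-1}\cap E$. Consider the event that $\omega,\omega'\in S$ and $|\omega\cdot\omega'|\le\tau_0$. Given an $E$ with $mR\1_S(E)\ge t$, its probability is at least $t^2/(2m^2)$.

The event is invariant under a change of sign of either point. By \eqref{eq:mix}, its total probability can thus be computed with the density $\E P_\tau(\omega,\omega')$. On the event, the kernel $P_\tau(\omega,\omega')$ is decreasing in $\tau\in[\tau_0,1)$. We may therefore replace $\tau$ by $\min\{\tau,\tau_0\}$ and use \eqref{eq:beckner}. This gives
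\[
\frac{t^2}2\,\mu(mR\1_S\ge t)\le m^2\,\E\,\sigma(S)^{2/(1+\min\{\tau,\tau_0\})}\le a^{2/(1+\tau_0)}\,\E m^{2\tau}\lesssim a^{2/(1+\tau_0)}.\qedhere
\]
\end{proof}

\subsection{Uniform integrability}
The next result replaces a compactness argument.

\begin{proposition}[Tail bound]\label{prop:tail}
There are absolute constants $\gamma,T_0>0$ such that, for all integers $T\ge T_0$, the set $\Omega\coloneqq\{(R\tilde u)^n>e^T\}$ satisfies
\[
\int_\Omega(R\tilde u)^n\dd\mu\lesssim\big(T^{-1}+\beta^\gamma\big)\beta .
\]
\end{proposition}

\begin{proof}
Let $\gamma_t$ be as in Lemma \ref{lem:small}(b) with $t\coloneqq e^{-5}/3$. Fix $0<\gamma\le\min\{\gamma_t,\frac1{10}\}$ such that
\begin{equation}\label{eq:gamma}
(1-5\gamma)(1+\gamma_t)\ge1+\gamma .
\end{equation}
We take $T_0\geq1/\gamma$ large in terms of $\gamma$. Put
\[
\mathrm d\nu\coloneqq(R\tilde u)^n\dd\mu,\qquad S\coloneqq\{\psi>1\},\qquad\psi_0\coloneqq\min\{\psi,1\},\qquad u_0\coloneqq1+\psi_0/p .
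\]
By Lemma \ref{lem:psi}(c),
\begin{equation}\label{eq:mass}
m\int_SF\dd\sigma\lesssim\beta .
\end{equation}
Also $\{\log F>1\}\subset S$, because $\log F\le\psi$.

\emph{Step 1. Subspaces on which $S$ carries much of the integral.} Let
\[
\cB_1\coloneqq\{mR(\tilde u\1_S)>(1+\gamma)R\tilde u\}.
\]
Let $\hat u$ be $\beta^{-1/p}\tilde u$ on $S$ and $\tilde u$ elsewhere. By \eqref{eq:mass} and Lemma \ref{lem:psi}(c), $\|\hat u\|_p^n\le(1+C/m)^m\lesssim1$. On $\cB_1$, the weighted inequality of arithmetic and geometric means gives $R\hat u\ge\beta^{-(1+\gamma)/n}R\tilde u$. Hence \eqref{eq:sph} implies $\nu(\cB_1)\lesssim\beta^{1+\gamma}$. Outside $\cB_1$ we have
\begin{equation}\label{eq:off}
R\tilde u\le\Big(1-\frac3{2m}\Big)^{-1}Ru_0\le e^{3/m}Ru_0\le9 .
\end{equation}

\emph{Step 2. Subspaces on which the bounded part is large.} Let $\cB_2\coloneqq\{mR\psi_0>\gamma T\}$ and $\chi\coloneqq\psi+\psi_0$. Outside $S$ we have $|\chi|\le\min\{4,8|v|\}$, and on $S$ we have $(1+\chi/p)^p\le eF\lesssim v^2$. Moreover $|\chi-4v|\lesssim v^2$ everywhere, and $\bar v=0$. By Lemma \ref{lem:psi}(d), we can use \eqref{eq:amp} with $b=C\beta$, and so
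\[
\int\Phi(mR\chi)\dd\mu\lesssim\beta .
\]
On $(\Omega\cap\cB_2)\setminus\cB_1$, Bernoulli's inequality and \eqref{eq:off} give
\[
(1+R\chi/p)^n\ge(R\tilde u+\gamma T/n)^n\ge(1+\gamma T/9)(R\tilde u)^n .
\]
For $y\ge0$ we have $1+y\le3(1+y/n)^{n/3}$. Hence $\Phi(y)\ge\frac12(1+y/n)^n$ once $(1+y/n)^n\ge e^{T_0}$. We conclude that $\nu((\Omega\cap\cB_2)\setminus\cB_1)\lesssim\beta/T$.

\emph{Step 3. The remaining subspaces.} For an integer $y\ge T$ let
\[
\Omega_y\coloneqq\{e^y<(R\tilde u)^n\le e^{y+1}\}\setminus(\cB_1\cup\cB_2),
\]
and suppose that this set is not empty. On it, $n\log Ru_0\le mR\psi_0\le\gamma y$. So \eqref{eq:off} gives $y\le3p+\gamma y$, and therefore $T\le y\le4p$.

Apply Jensen's inequality to $\log(u_0/\tilde u)$, with respect to the probability density $\tilde u/R\tilde u$ on $\Sph^{n-1}\cap E$. Since $u_0=\tilde u$ outside $S$ and $u_0\ge1$ on $S$, we obtain
\begin{equation}\label{eq:gibbs}
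(1-\gamma)y\le n\log\frac{R\tilde u}{Ru_0}\le\frac{mR(\1_S\,\tilde u\log F)}{R\tilde u}\qquad\text{on }\Omega_y .
\end{equation}

We first discard the values of $F$ far above $e^y$. Let
\[
Z\coloneqq mR\big(\1_{\{\log F>(1+\gamma)y\}}\,\tilde u\log F\big).
\]
We have $\tilde u=F^{1/p}$ and $1/p\le4/T$. So, for large $T_0$, \eqref{eq:mass} implies
\[
\int Z\dd\mu\lesssim\beta\sup_{s>(1+\gamma)y}se^{-(1-4/T)s}\le\beta e^{-(1+\gamma/2)y}.
\]
By Markov's inequality, $\nu(\Omega_y\cap\{Z>1\})\lesssim\beta e^{-\gamma y/2}$.

Now let
\[
S_y\coloneqq\{(1-5\gamma)y<\log F\le(1+\gamma)y\}\subset S,\qquad x\coloneqq\frac{mR(\tilde u\1_{S_y})}{R\tilde u}.
\]
On $\Omega_y\cap\{Z\le1\}$ we have $R\tilde u\ge1$. Thus \eqref{eq:gibbs} and the definition of $\cB_1$ give
\[
(1-\gamma)y\le(1-5\gamma)(1+\gamma)y+6\gamma yx+1 .
\]
As $\gamma y\ge1$, it follows that $x\ge1/3$. On $S_y$ we have $\tilde u\le e^{(1+\gamma)y/p}\le e^5$. Therefore
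\[
\Omega_y\cap\{Z\le1\}\subset\{mR\1_{S_y}\ge t\}.
\]
By \eqref{eq:mass}, $m\sigma(S_y)\lesssim\beta e^{-(1-5\gamma)y}$. Lemma \ref{lem:small}(b) and \eqref{eq:gamma} now give
\[
\nu(\Omega_y\cap\{Z\le1\})\lesssim\beta^{1+\gamma}e^{-\gamma y}.
\]
Summing over $y\ge T$ and adding the bounds of Steps 1 and 2 finishes the proof.
\end{proof}

\subsection{Local analysis}
As in \cite{DEFFL}, we cut the perturbation into three pieces according to its size.

\begin{proof}[Proof of Proposition \ref{prop:gap} for $p>3/2$]
Fix an integer $T\ge T_0$ and $0<\epsilon\le\frac12$, and let $\beta\le\epsilon^2$. Below, $o(\beta)$ refers to $\beta\to0$ for fixed $T$ and $\epsilon$, uniformly in $n$, $m$, and $u$. Let $\psi_1,\psi_2,\psi_3$ be $\psi$ times the indicator functions of
\[
\{|v|\le\epsilon\},\qquad\{\epsilon<|v|\le1/\epsilon\},\qquad\{v>1/\epsilon\},
\]
respectively. Put $Y_i\coloneqq mR\psi_i$, $v_1\coloneqq v\1_{\{|v|\le\epsilon\}}$, and $\beta_1\coloneqq m\|v_1\|_2^2\le\beta$.

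\emph{Step 1. The mean and the two larger pieces.} Since $\bar v=0$, Lemma \ref{lem:psi}(a) and (b) give
\begin{equation}\label{eq:mean}
m\bar\psi\le-\Big(1-\frac2p\Big)\beta_1+\frac12(\beta-\beta_1)+C\epsilon\beta .
\end{equation}
We have $|\psi_2|\lesssim\epsilon^{-2}\1_{\{|v|>\epsilon\}}$, $m\sigma(|v|>\epsilon)\le\beta/\epsilon^2$, and $0\le\psi_3\lesssim\epsilon^{2/3}v^2$. With Lemma \ref{lem:small}(a), this yields
\begin{equation}\label{eq:Y23}
\|Y_2\|_2^2=o(\beta),\qquad Y_3\ge0,\qquad\int Y_3\dd\mu\lesssim\epsilon^{2/3}\beta .
\end{equation}

\emph{Step 2. The small piece.} From $\bar v=0$ we get $m|\bar v_1|\le\beta/\epsilon$, and hence $m|\bar\psi_1|\lesssim\beta/\epsilon$. By Lemma \ref{lem:psi}(a) and (d), we can use \eqref{eq:amp} with $\chi=\pm\psi_1/\epsilon$ and $b=C\beta/\epsilon^2$. Since $\Phi(y)\ge y^3/27$ for $y\ge0$, it follows that
\begin{equation}\label{eq:cubic}
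\int|Y_1|^3\dd\mu\lesssim\epsilon\beta .
\end{equation}

Up to sign, $v_1$ and $v-v_1$ have the same component in $\cH_2$. By \eqref{eq:beckner} and H\"older's inequality, its norm is at most
\[
3\|v-v_1\|_{4/3}\le3(\beta/\epsilon^2)^{1/4}\|v\|_2 .
\]
We also have $\|\psi_1-2v_1\|_2\lesssim\epsilon\|v\|_2$ and, by \eqref{eq:Lambda}, $\frac{n-1}{2n}m^2\Lambda_1=\frac m2(1-\frac1p)$. We expand $\psi_1$ in spherical harmonics and use $\Lambda_\ell\le\frac34\Lambda_1$ for $\ell\ge2$. This gives
\begin{equation}\label{eq:quad}
\frac{n-1}{2n}\|Y_1\|_2^2\le\frac32\Big(1-\frac1p\Big)\beta_1+C\epsilon\beta+o(\beta).
\end{equation}

\emph{Step 3. Conclusion.} Let $W\coloneqq Y_1+Y_2$, so that $-n\le W\le Y$. At a point outside $\Omega$, the first three derivatives of $\Phi$ are bounded by $e^T$ on the interval $(-n,\max\{Y,0\}]$. Taylor's formula gives
\begin{align*}
\Phi(Y)&\le\Phi(W)+e^TY_3\le\frac{n-1}{2n}W^2+e^T\min\{|W|^3,W^2\}+e^TY_3\\
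&\le\frac{n-1}{2n}W^2+e^T\big(8|Y_1|^3+4Y_2^2+Y_3\big).
\end{align*}
On $\Omega$ we use $\Phi(Y)\le(R\tilde u)^n$ and Proposition \ref{prop:tail}. Inserting these bounds and \eqref{eq:mean}--\eqref{eq:quad} into \eqref{eq:start}, we arrive at
\[
\|Ru\|_n^n\le1+\Big(\frac12+\frac1{2p}\Big)\beta_1+\frac12(\beta-\beta_1)+C\big(T^{-1}+e^T\epsilon^{2/3}\big)\beta+o(\beta).
\]
Since $p>3/2$, the second and third terms add up to at most $\frac56\beta$. We choose first $T$, then $\epsilon$, and then $\beta_0$, so that the last two terms add up to at most $\beta/24$. All three choices are absolute, and $\frac56+\frac1{24}=\frac78$.
\end{proof}

\section{Optimality of the results}\label{sec:opt}

Here $n$ and $m$ are fixed. The functions $h_A$ are parametrized injectively by the positive definite matrices $A\in SL(n)$, and $h_A^{p/2}\rightharpoonup0$ in $L^2$ as $A\to\infty$. So $h_A$ can be close to $1$ in $L^p$ only if $A$ is close to the identity. Near the identity, the maps $A\mapsto h_A^{p/2}$ and $A\mapsto h_A^p$ are smooth immersions into $C(\Sph^{n-1})$, and their tangent space at $1$ is $\cH_2$.

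\subsection{Optimality of the quadratic power and of the factor $\kappa$}
Take $H\in\cH_4$ with $\|H\|_2=1$. For small $t>0$ define $u_t\in\mathcal P$ by
\[
u_t^{p/2}=\frac{1+tH}{\sqrt{1+t^2}}.
\]
Since $H\perp\cH_2$, we have $\dist(u_t)=t+o(t)$. Taylor expansion and Lemma \ref{lem:spec} give
\[
\delta(u_t)=2\kappa\,(1-\Lambda_2/\Lambda_1)\,t^2+o(t^2).
\]
So the power $2$ and the order of $\kappa$ are optimal in Theorems \ref{thm:euclid} and \ref{thm:sph}.

For the star-shaped set $K_t$ with $u_{K_t}=u_t$ we have
\[
\alpha(K_t)=2t\inf_{Q\in\cH_2}\|H-Q\|_1+o(t).
\]
By \eqref{eq:beckner}, $\|H-Q\|_4\le12\|H-Q\|_2$. H\"older's inequality then gives $\|H-Q\|_1\ge12^{-2}\|H-Q\|_2\ge12^{-2}$. This proves the same optimality for Theorem \ref{thm:sets}.

\subsection{Optimality of the power $\max\{2,p\}$ for the $L^p$-distance}
The $L^p$-distance from $u_t$ to the optimizers is of order $t$, so the power cannot be smaller than $2$. To see that it cannot be smaller than $p$, let $u\coloneqq(1+\1_S)/\|1+\1_S\|_p$ with $\sigma(S)\to0$. From $\|Ru\|_n\ge\bar u$ we get $\delta(u)=O(\sigma(S))$. The optimizers closest to $u$ tend to $1$ in $L^p$, hence uniformly. So the distance is eventually at least $\frac12\sigma(S)^{1/p}$.

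\appendix
\section{Projective invariance}\label{app}

We recall the standard changes of variables used above; see also \cite{Ch14,Fl,Gr}.

\subsubsection*{Passing from Euclidean space to the sphere}
Write $\langle x\rangle\coloneqq(1+|x|^2)^{1/2}$. To a function $f$ on $\R^d$ associate the even function $u$ on $\Sph^{n-1}$ with
\[
u\big((x,1)/\langle x\rangle\big)=\langle x\rangle^mf(x).
\]
In these coordinates $\mathrm d\sigma$ is a multiple of $\langle x\rangle^{-n}\dd x$. Since $mp=n$, integrals of $p$-homogeneous expressions in $f$ and in $u$ agree up to a constant factor. This applies to $|f|^p$ and to $(f^{\langle p/2\rangle}-h^{\langle p/2\rangle})^2$.

Let $\pi$ be a $k$-plane at distance $t$ from the origin, and let $E\in G$ be the span of $\pi\times\{1\}$. The surface measure on $\Sph^{n-1}\cap E$ pulls back to $\langle t\rangle\langle x\rangle^{-m}\dd x$ on $\pi$. Hence $Ru(E)$ is a constant multiple of $\langle t\rangle\mathcal Tf(\pi)$. Moreover, $\mathrm d\mu(E)$ is a multiple of $\langle t\rangle^{-n}\dd\pi$. So $\|Ru\|_n$ is a constant multiple of $\|\mathcal Tf\|_n$.

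The function $h_A$ corresponds to $|A(x,1)|^{-m}$. Completing the square brings this into the form $a(1+|Lx|^2)^{-m/2}$. In particular $u=1$ is an optimizer, and \eqref{eq:kplane} becomes \eqref{eq:sph}.

\subsubsection*{The action of $SL(n)$}
The map $\omega\mapsto A\omega/|A\omega|$ has Jacobian $|A\omega|^{-n}$. This gives $\|u_A\|_p=\|u\|_p$ and
\[
\int u_A^{p/r}\dd\sigma=\int u^{p/r}h_{A^{-1}}^{p-p/r}\dd\sigma,
\]
as used in \eqref{eq:Dr}. Let $J_A(E)$ be the factor by which $A$ scales volumes in $E$. The same computation inside $E$ shows that $Ru_A(E)=Ru(AE)/J_A(E)$. The map $E\mapsto AE$ of $G$ has Jacobian $J_A(E)^{-n}$ \cite{FT}. Therefore $\|Ru_A\|_n=\|Ru\|_n$.

\begin{thebibliography}{DEFFL25}

\bibitem[B\'E85]{BaE} D.~Bakry and M.~\'Emery, \emph{Diffusions hypercontractives}, S\'eminaire de Probabilit\'es XIX, Lecture Notes in Math. 1123, Springer, 1985, 177--206.

\bibitem[BL97]{BL} A.~Baernstein II and M.~Loss, \emph{Some conjectures about $L^p$ norms of $k$-plane transforms}, Rend. Sem. Mat. Fis. Milano \textbf{67} (1997), 9--26.

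\bibitem[Bec92]{Be} W.~Beckner, \emph{Sobolev inequalities, the Poisson semigroup, and analysis on the sphere $S^n$}, Proc. Natl. Acad. Sci. USA \textbf{89} (1992), 4816--4819.

\bibitem[BE91]{BE} G.~Bianchi and H.~Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. \textbf{100} (1991), 18--24.

\bibitem[BLL74]{BLL} H.~J. Brascamp, E.~H. Lieb, and J.~M. Luttinger, \emph{A general rearrangement inequality for multiple integrals}, J. Funct. Anal. \textbf{17} (1974), 227--237.

\bibitem[Bus53]{Bu} H.~Busemann, \emph{Volume in terms of concurrent cross-sections}, Pacific J. Math. \textbf{3} (1953), 1--12.

\bibitem[BS60]{BS} H.~Busemann and E.~G. Straus, \emph{Area and normality}, Pacific J. Math. \textbf{10} (1960), 35--72.

\bibitem[Chr84]{Ch84} M.~Christ, \emph{Estimates for the $k$-plane transform}, Indiana Univ. Math. J. \textbf{33} (1984), 891--910.

\bibitem[Chr14]{Ch14} M.~Christ, \emph{Extremizers of a Radon transform inequality}, Advances in Analysis: The Legacy of Elias M. Stein, Princeton Univ. Press, 2014, 84--107.

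\bibitem[Chr17]{Ch17} M.~Christ, \emph{A sharpened Riesz--Sobolev inequality}, preprint, 2017.

\bibitem[DEFFL25]{DEFFL} J.~Dolbeault, M.~J. Esteban, A.~Figalli, R.~L. Frank, and M.~Loss, \emph{Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence}, Camb. J. Math. \textbf{13} (2025), 359--430.

\bibitem[Dro14]{Dr14} A.~Drouot, \emph{Sharp constant for a $k$-plane transform inequality}, Anal. PDE \textbf{7} (2014), 1237--1252.

\bibitem[Dro15]{Dr15} A.~Drouot, \emph{Quantitative form of certain $k$-plane transform inequalities}, J. Funct. Anal. \textbf{268} (2015), 1241--1276.

\bibitem[FZ22]{FZ} A.~Figalli and Y.~R.-Y. Zhang, \emph{Sharp gradient stability for the Sobolev inequality}, Duke Math. J. \textbf{171} (2022), 2407--2459.

\bibitem[Flo16]{Fl} T.~C. Flock, \emph{Uniqueness of extremizers for an endpoint inequality of the $k$-plane transform}, J. Geom. Anal. \textbf{26} (2016), 570--602.

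\bibitem[FPR25]{FPR} R.~L. Frank, J.~W. Peteranderl, and L.~Read, \emph{Sharp quantitative integral inequalities for harmonic extensions}, arXiv preprint, August 2025.

\bibitem[FT71]{FT} H.~Furstenberg and I.~Tzkoni, \emph{Spherical functions and integral geometry}, Israel J. Math. \textbf{10} (1971), 327--338.

\bibitem[Gal26]{Gal} Y.~Galanos, \emph{Euler--Lagrange flow monotonicity for the Radon transform}, arXiv:2610.39818.

\bibitem[Gar07]{Ga} R.~J. Gardner, \emph{The dual Brunn--Minkowski theory for bounded Borel sets: dual affine quermassintegrals and inequalities}, Adv. Math. \textbf{216} (2007), 358--386.

\bibitem[Gri91]{Gr} E.~L. Grinberg, \emph{Isoperimetric inequalities and identities for $k$-dimensional cross-sections of convex bodies}, Math. Ann. \textbf{291} (1991), 75--86.

\bibitem[KR11]{KR} B.~Klartag and O.~Regev, \emph{Quantum one-way communication can be exponentially stronger than classical communication}, Proc. 43rd ACM Symposium on Theory of Computing, 2011, 31--40.

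\bibitem[MSY25]{MSY} E.~Milman, S.~Shabelman, and A.~Yehudayoff, \emph{Fixed and periodic points of the intersection body operator}, Invent. Math. (2025).

\bibitem[Rog57]{Ro} C.~A. Rogers, \emph{A single integral inequality}, J. London Math. Soc. \textbf{32} (1957), 102--108.

\bibitem[YZ26]{YZ} Q.~Yang and S.~Zhang, \emph{Sharp quantitative integral inequalities for general conformally invariant extensions}, arXiv:2603.06967.

\bibitem[ZZ26]{ZZ} Y.~Zhou and W.~Zou, \emph{Gradient stability for the Sobolev inequality with optimal dimensional dependence}, arXiv:2611.16946.

\end{thebibliography}

\end{document}
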